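\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\KL}{KL}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Approximating the optimal online policy for the intersection of $k$ matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study Bayesian online selection subject to $k$ arbitrary matroid constraints. For every $\epsilon>0$ and all large $k$, we give a polynomial-time policy that earns at least $(4-\epsilon)/k$ times the value of the optimal online policy. The value distributions and the known arrival order are arbitrary. The guarantee inherited from matroid prophet inequalities is $1/(\mathrm{e}(k+1))$, and the constant $4$ coincides with the hardness threshold of the offline problem.
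\\ \\
\noindent\textbf{Keywords.} Bayesian online selection, matroid intersection, philosopher inequality, local relaxation, randomized rounding
\end{abstract}

\section{Introduction}

In \emph{Bayesian online selection}, elements with independent random values arrive one at a time. Each must be accepted or rejected on arrival, and the accepted set has to be feasible. A central case is that of sets independent in each of $k$ matroids. For this case, Kleinberg and Weinberg \cite{KW} obtained a $1/(4k-2)$ fraction of the expected offline optimum, and Feldman, Svensson and Zenklusen \cite{FSZ} improved the fraction to $1/(\mathrm{e}(k+1))$. The fraction $1/(k+1)$ is known for random arrival order \cite{AW} and for bundles of at most $k$ items \cite{CCFPW}.

From a computational point of view, the natural benchmark is the \emph{optimal online policy}, which is the solution of an exponentially large dynamic program. Guarantees against it are called \emph{philosopher inequalities}; see \cite{ANSS} for laminar matroids and \cite{PPSW} for matchings. The problem contains offline $k$-matroid intersection, where local search gives ratios close to $k/2$ \cite{LSV,ST} and where the best leading coefficient is the subject of very recent work \cite{Almost,Settling}. Offline algorithms may revise their choices and pick the order in which they commit to elements. It is therefore not clear whether their guarantees survive online.

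In this paper, we show that the optimal online policy can be approximated within a factor $(1/4+\epsilon)k$, for arbitrary matroids, distributions and known arrival orders. A smaller coefficient would cross the hardness threshold for offline $k$-dimensional matching.

Section \ref{sec:prelim} contains the definitions and Section \ref{sec:results} the results. Sections \ref{sec:pre}, \ref{sec:round} and \ref{sec:online} contain the proofs for the preprocessing, the rounding and the online implementation, respectively.

\section{Preliminaries}
\label{sec:prelim}

We write $[k]=\{1,\dots,k\}$ and $x(A)=\sum_{e\in A}x_e$. A \emph{$\rho$-sample} of a set contains each of its elements independently with probability $\rho$.

\paragraph{Instances.}
A ground set $E$ of size $n$ is partitioned into sets $E_1,\dots,E_T$. Each $e\in E$ has a rational value $w_e>0$ and a rational probability $q_e>0$, with $q(E_t)\le1$. In period $t$, independently of the other periods, at most one element of $E_t$ arrives, and it is $e$ with probability $q_e$. A policy knows these data and decides irrevocably whether to accept each arrival. The accepted set must be independent in the loopless matroids $M_1,\dots,M_k$ on $E$, which are given by independence oracles. An element with a finitely supported random value is modeled by one parallel copy for each positive value.

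We denote by $\OPT$ the largest expected value of a policy, with no restriction on running time. For $I\subseteq E$, we let $I^{<t}=I\cap(E_1\cup\dots\cup E_{t-1})$.

\paragraph{Matroids.}
For a matroid $M$ with rank function $r$, closure $\cl$ and independence polytope $P(M)$, let
$$r(I\mid A)=r(I\cup A)-r(A),\qquad \nu(I\mid A)=|I|-r(I\mid A),\qquad \sqcap(D,Y)=r(D)-r(D\mid Y).$$
A subscript $i$ refers to $M_i$. We regard $M/A$ as a matroid on $E$ whose set of loops is $\cl(A)$, and every non-loop as parallel to itself. Both $\nu$ and $\sqcap$ are nondecreasing in each argument, and $\sqcap$ is symmetric. The sets $D$ and $Y$ are \emph{skew} if $\sqcap(D,Y)=0$. In that case, contracting a subset of $Y$ does not change the matroid on $D$.

If $F$ is the complement in $O$ of a basis of $O$ in $M/A$, then
\begin{equation}\label{eq:basis}
|F|=\nu(O\mid A)\qquad\text{and}\qquad \nu(I\mid A)\le|I\cap F|\quad\text{for all }I\subseteq O.
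\end{equation}
Moreover, $\nu(O\mid A)\le|A|$ when $O$ is independent in $M$.

\paragraph{Constants.}
Let $1/\delta\ge100$ be an integer. The following constants depend only on $\delta$:
\begin{gather*}
\tau=\lceil4\ln(1/\delta)\rceil,\quad \bar a=\lceil\exp(4\tau\mathrm{e}^{\tau}/\delta^2)\rceil,\quad R=\bar a^2/\delta^2,\quad L=4(\bar a+1)/\delta^2,\quad h=1/L,\\
\theta_0=\delta/(2R\tau),\quad J_0=2^{L+1}R/\delta,\quad C=2^{L+2}R\tau,\quad \Gamma=2C^2/\delta,\quad W=\Gamma^{1/\delta}.
\end{gather*}
We then choose sufficiently large integers $1/\rho$, $\Lambda$ and $k_0$, in this order, assume $k\ge k_0$, and put
$$J=\frac{J_0}{\delta\rho},\quad m=\rho^{-4},\quad H=2W\rho^{-3},\qquad p=\frac{J_0}{\rho k},\quad \sigma=\frac{C}{\rho k},\quad \lambda=\frac{\Lambda}{k}.$$
The notation $O(\cdot)$ hides factors that depend only on $\delta$. The notation $o(1)$ refers to $k\to\infty$ with $\delta,\rho,\Lambda$ fixed, uniformly over instances.

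\paragraph{Bands.}
We first delete all elements for which $\lfloor\log_\Gamma w_e\rfloor$ has a given residue modulo $1/\delta$. The remaining elements fall into nonempty \emph{bands} $B_1,B_2,\dots$ with largest values $\omega_1>\omega_2>\cdots$, such that every value in $B_b$ is at least $\omega_b/W$ and at least $\Gamma\omega_{b+1}$. We write $B_{<b}$ and $B_{\le b}$ for the corresponding unions. If $\bar x\ge0$ and $w^\top\bar x\le\Omega$, then
\begin{equation}\label{eq:bands}
\sum_b\omega_b\bar x(B_{<b})\le\frac{2\Omega}{\Gamma},\qquad
\sum_b\omega_b\bar x(B_b)\le W\Omega,\qquad
\sum_b\omega_b\bar x(B_{\le b})\le2W\Omega .
\end{equation}

Let $O^*$ be the set of undeleted elements accepted by an optimal policy, and let $x^*_e=\Pr[e\in O^*]$. A \emph{guess} consists of a residue and a number $\Omega$. It is \emph{correct} if
$$(1-\delta)\OPT\le w^\top x^*\le\Omega\le(1+\delta)w^\top x^*.$$
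Since $\max_eq_ew_e\le\OPT\le n\max_eq_ew_e$, we can list polynomially many guesses, one of which is correct. The remaining definitions refer to a fixed guess.

\paragraph{Reserves.}
A \emph{reserve} $Z$ consists of a chain $Z_{i1}\subseteq Z_{i2}\subseteq\cdots\subseteq E$ for each $i\in[k]$, with one set for each band. Its \emph{cost} is $c(Z)=\sum_{i,b}\omega_b|Z_{ib}|$. If $e\in B_b$ is not a loop of $M_i/Z_{ib}$, we let $[e]^Z_i$ be the set of elements of $B_b$ parallel to $e$ in that matroid.

Let $V$ be the set of elements for which all $k$ of these classes are defined. For $e\in V$, let $N(e)=V\cap\bigcup_i[e]_i^Z$. Thus $e\in N(e)$, and $f\in N(e)$ if and only if $e\in N(f)$. The \emph{centers} are the elements of $V$, together with a new symbol $e^\circ$ for each $e\in V$, for which $N(e^\circ)=\{e\}$.

Given $\bar x$ as in \eqref{eq:bands}, let $\psi_i^Z(e)=\min\{2,\bar x([e]_i^Z)\}$, with $\psi_i^Z(e)=2$ for loops, and let
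$$\Psi(Z)=\sum_{i,b}\omega_b\sum_{e\in B_b}\bar x_e\psi_i^Z(e).$$
The potential $\Psi$ is nondecreasing under componentwise inclusion, and $0\le\Psi\le2Wk\Omega$.

\paragraph{The relaxation.}
Given a reserve $Z$, the variables are a vector $x\in\R^V_+$, extended by zero to $E$, and a probability distribution $y_z$ for each center $z$. The distribution $y_z$ is on the sets $I\subseteq N(z)$ that have at most $J$ elements and at most one element from each period. The constraints are:
\begin{itemize}
\item[(L1)] $w^\top x\ge(1-3\delta)\Omega$, $\ x\le q$, and $x(N(e))\le k$ for all $e\in V$.
\item[(L2)] $\Pr_{y_z}[e\in I]=px_e$ for all $z$ and all $e\in N(z)$.
\item[(L3)] $\Pr_{y_z}[I^{<t}=P,\ e\in I]\le pq_e\Pr_{y_z}[I^{<t}=P]$ for all $z$, $t$, $e\in E_t$ and $|P|\le J$.
\item[(L4)] For each pair $(i,A)$ with $i\in[k]$ and $A\subseteq E$, there is $u\in\R^E_+$ with $u(E)\le|A|$ such that $\Ex_{y_z}\nu_i(I\mid A)\le p\,u(N(z))$ for all $z$.
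\end{itemize}
The system (L1)--(L3) has polynomial size. For a single pair $(i,A)$, condition (L4) defines a polyhedron over which we can separate by linear programming.

\paragraph{Slots.}
Let $(x,y)$ satisfy (L1)--(L3). Put $\mu_e=x_e/k$ and $\mu_{e^\circ}=\delta$, so that $\mu(N(e))\le1$. A \emph{slot} $s=(j,z,\ell)$ consists of a round $j\in\{0,\dots,\tau L-1\}$, a center $z$ and a scale $\ell\in[L]$. Its band is the one that contains $N(z)$. Independently of the other slots, its \emph{trajectory} $I_s$ is drawn from $y_z$ with probability
$$\alpha_s=\frac{hR2^\ell\mu_z}{LJ_0}\le h\delta,$$
and is empty otherwise. Let $S_s^+$ be a $\rho$-sample of $I_s$, and let $X_b$ be the union of the sets $S_s^+$ over the slots in bands before $b$.

For $I\neq\emptyset$, let $\pi_I=\sum_s\Pr[I_s=I]$. The slots with center $z$ satisfy $p\sum_s\alpha_s\le\sigma\mu_z/2$, and $\sum_{z:e\in N(z)}\mu_z\le2$ for every $e$. Therefore
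\begin{equation}\label{eq:load}
\sum_{I\ni e}\pi_I\le\sigma x_e,\qquad\text{and}\qquad \sum_I\pi_I\,\nu_i(I\mid A)\le\sigma|A|\ \text{ if (L4) holds for }(i,A).
\end{equation}

For $0\le t\le 4m$, let $\Y^t$ be the random family that contains each nonempty $I$ independently with probability $t\pi_I$. The nonempty trajectories can be coupled to form a subfamily of $\Y^2$. Indeed, $I_s$ can be generated as the first point, if any, of a Poisson process of intensity $-\ln(1-\alpha_s)y_z\le2\alpha_sy_z$. Finally, let $Y_b$ be the union of the members of $\Y^{4m}$ that lie in $B_{\le b}$.

\paragraph{Plans.}
A \emph{plan} is a tuple $(\bar x,Z,x,y,Z')$, where $Z\subseteq Z'$ are reserves, with the following properties.
\begin{itemize}
\item[(P1)] $\bar x\in\bigcap_iP(M_i)$, $\ w^\top\bar x\le\Omega$, $\ x\le\bar x$, and $(x,y)$ satisfies (L1)--(L3) for $Z$.
\item[(P2)] $c(Z')\le\rho^3\Omega$ and $\Psi(Z')-\Psi(Z)\le\rho^3k\Omega$.
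\item[(P3)] For all $i,b$ and all $D\subseteq E$ with $|D|\le2J$, the probability that $D$ is not skew to $Y_b$ in $M_i/Z'_{ib}$ is at most $\lambda$.
\item[(P4)] For all $i,b$ and each $X\in\{\emptyset,X_b,Y_b\}$, the probability that (L4) fails for $(i,Z'_{ib}\cup X)$ is at most $k^{-2}$.
\end{itemize}
By \eqref{eq:load}, properties (P1) and (P4) imply that, for these three choices of $X$,
\begin{equation}\label{eq:avg}
\sum_{I\subseteq B_{\le b}}\pi_I\,\Ex\,\nu_i(I\mid Z'_{ib}\cup X)\le\sigma\big(|Z'_{ib}|+\Ex|X|+k^{-2}\bar x(B_{\le b})\big).
\end{equation}
We denote the left-hand side for $X=Y_b$ by $\Phi_{ib}$. Since $\Ex|Y_b|\le4m\sigma\bar x(B_{\le b})$,
\begin{equation}\label{eq:Phi}
\Phi_{ib}\le\sigma\big(|Z'_{ib}|+5m\sigma\bar x(B_{\le b})\big).
\end{equation}

\paragraph{Configurations.}
A plan defines the following offline experiment. Every center $z$ has a multiplier $a_z\in[0,\bar a]$, initially $1$. The multipliers $a_{e^\circ}$ never change. At the start of a round, put
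$$\tilde\mu_z=a_z\mu_z,\qquad d_f=\delta+\tilde\mu(N(f)),\qquad \theta_{zf}=\max\Big\{\theta_0,\frac{a_za_f}{Rd_f^2}\Big\}\le1 .$$
Each slot $s=(j,z,\ell)$ of the round \emph{marks} each $f\in S_s^+$ independently with probability $2^{-\ell}\theta_{zf}$. Let $S_s$ be its set of marks. For $v\in V$, let $\xi_v$ be the probability, given the earlier rounds, that this round marks no element of $N(v)$. If an element of $N(v)$ is marked, then $a_v$ becomes $0$. Otherwise it becomes $\min\{\bar a,a_v/\xi_v\}$. A mark $e$ of slot $s$ is \emph{clean} if no other slot, in any round, marks an element of $N(e)$.

Order the slots by band, then by round, and then arbitrarily. Order the marks by slot and then by period. A mark in band $b$ is \emph{vetoed by $i$} if it is spanned in $M_i/Z'_{ib}$ by the preceding marks. Each mark that is not vetoed by any $i$ is \emph{kept} independently with probability $1-\delta$. The kept marks are distinct elements and form an independent set of every $M_i$.

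The \emph{content} of slot $s$ consists of $I_s$, $S_s$ and its set of kept marks. A \emph{configuration} lists the contents of all slots, and $\Pi$ denotes its distribution. Since $J$ and the number of rounds are constants, the probability of a given configuration is a rational number computable in polynomial time.

\section{Main results}
\label{sec:results}

\subsection{The approximation guarantee}

\begin{theorem}\label{thm:main}
For every $\epsilon>0$ there is $k_0$ such that, for all $k\ge k_0$, there is a randomized policy of expected value at least $\frac{4-\epsilon}{k}\OPT$. Its expected running time is polynomial in $k$ and the input size, with an exponent that depends only on $\epsilon$.
\end{theorem}

To the best of our knowledge, no guarantee above $(1+o(1))/k$ was known for arbitrary matroids. No such guarantee can be proved against the standard linear relaxation, whose integrality gap is $k-1$ for $k$-dimensional matching when $k-1$ is a prime power \cite{CL}.

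When all arrivals are deterministic, a policy is a randomized algorithm for offline $k$-matroid intersection. A constant larger than $4$ in Theorem \ref{thm:main} would therefore approximate $k$-dimensional matching with a leading coefficient below $1/4$. This is the hardness threshold of \cite[Theorem 26]{Almost}, stated there for deterministic algorithms under $\mathrm{NP}\ne\mathrm{ZPP}$. For randomized algorithms, see \cite{Settling} and the earlier bound of $k/(12+\epsilon)$ in \cite{LST}.

We claim no novelty for the offline special case of Theorem \ref{thm:main}, for which we refer to \cite{Almost,Settling}. Our proofs do not rely on those papers. We also note that $k_0$ is very large, and that the theorem does not bound the ratio to the expected offline optimum.

\subsection{Tools to prove Theorem \ref{thm:main}}

The first tool says that the relaxation is valid for every cheap reserve.

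\begin{proposition}\label{prop:valid}
If the guess is correct and $c(Z)\le\delta\Omega$, then (L1)--(L4) have a solution with $x\le x^*$.
\end{proposition}

Each set $N(z)$ is covered by $k$ rank-one constraints, so a sparse sample of the optimal solution inside it has bounded size and can be described exactly. Constraint (L3) is a local version of the online constraints used in \cite{PPSW}, and a local strengthening of the hypergraph matching relaxation appears in \cite{CL}. The proof is given in Section \ref{sec:valid}.

\begin{theorem}[Preprocessing]\label{thm:plan}
There is a randomized polynomial-time algorithm that, given a guess, returns a tuple or reports failure. Except with exponentially small probability, any returned tuple is a plan, and a tuple is returned if the guess is correct.
\end{theorem}

Theorem \ref{thm:plan} is proven in Section \ref{sec:plan} by the round-or-cut method \cite{CFLP}. The reserve is built by contracting sets that are too likely to be spanned in part, which adapts the chain construction of \cite{FSZ}.

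\begin{theorem}[Marking]\label{thm:mark}
For every plan, each $v\in V$ is a clean mark of some slot with probability at least $4(1-26\delta)x_v/k$.
\end{theorem}

The marking process is a semi-random process with compensating weights, in the tradition of \cite{Johansson,MS}. The constant $4$ comes from the inequality $c(d-c)\le d^2/4$. The details are in Section \ref{sec:mark}.

\begin{theorem}[Vetoes]\label{thm:veto}
For every plan, the expected value of the clean marks that are vetoed is at most $3\delta\Omega/k$.
\end{theorem}

The reason is that, once the reserve is contracted, almost all dependencies among the marks are parallel pairs. Theorem \ref{thm:veto} is proven in Section \ref{sec:veto}.

\begin{theorem}[Online implementation]\label{thm:online}
For every plan, there is a policy running in expected polynomial time whose expected value is at least that of the kept marks under $\Pi$, minus $\delta\Omega/k$.
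\end{theorem}

The policy holds a simulated configuration and resamples it period by period, coupling the new sample with the actual arrival. A related way of maintaining a simulated solution is used for contention resolution in \cite{ANN}. The difficulty here is that a cheap element may arrive before a valuable one that should have vetoed it. Property (P3) limits the effect of one slot on all the others, regardless of the number of bands. The proof is given in Section \ref{sec:online}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Run the algorithm of Theorem \ref{thm:plan} on every guess, and use a returned tuple with the largest $\Omega$. With probability at least $1-\delta$, it is a plan and $\Omega\ge(1-\delta)\OPT$. In that case, (L1) and Theorems \ref{thm:mark}--\ref{thm:online} give expected value at least
$$\Big((1-\delta)\big(4(1-26\delta)(1-3\delta)-3\delta\big)-\delta\Big)\frac{\Omega}{k}\ge(4-124\delta)\frac\Omega k .$$
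The policy only accepts kept marks, so it is feasible even if the preprocessing errs. It remains to take $\delta\le\epsilon/132$.
\end{proof}

\section{Proofs for the preprocessing}
\label{sec:pre}

\subsection{Proof of Proposition \ref{prop:valid}}
\label{sec:valid}

Scan $O^*$ in order of arrival. Discard $e\in B_b$ if, in some $M_i/Z_{ib}$, it is spanned by the previously retained elements of $B_b$. Matroid $i$ causes at most $\nu_i(O^*\mid Z_{ib})\le|Z_{ib}|$ discards in band $b$, so the discarded value is at most $c(Z)$. The retained set $O$ lies in $V$, and $|O\cap N(z)|\le k$ for every center $z$. Thus $x_e=(1-\delta)\Pr[e\in O]$ satisfies (L1) and $x\le x^*$.

For a center $z$, take a $p$-sample of $O\cap N(z)$ and retain its first $J$ elements. Given that $e$ is sampled, it is cut off with probability at most $pk/J=\delta$, by Markov's inequality. Hence $e$ remains with probability at least $px_e$. Deleting each element independently with a suitable probability gives a set $I$ whose distribution $y_z$ satisfies (L2).

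The set $I^{<t}$ is independent of the arrival of $e\in E_t$ and of the coin that samples $e$. This gives (L3). For (L4), let $F$ be as in \eqref{eq:basis} for $O$ and $M_i/A$, and put $u_e=\Pr[e\in F]$. Then $u(E)\le|A|$. Since the sampling coins are independent of $O$, we have $\Ex\,\nu_i(I\mid A)\le\Ex|I\cap F|\le p\,u(N(z))$. \qed

\subsection{Proof of Theorem \ref{thm:plan}}
\label{sec:plan}

We start with the construction of $Z'$.

\begin{lemma}\label{lem:reserve}
Let $(\bar x,Z,x,y)$ satisfy (P1). In polynomial time we can find either a pair $(i,A)$ that violates (L4), or a reserve $Z'\supseteq Z$. Except with exponentially small probability, a returned reserve satisfies (P3), (P4) and
$$c(Z')\le2c(Z)+2^{-H}\rho^3\Omega .$$
\end{lemma}

\begin{proof}
For each $i$, treat the bands in the order $b=1,2,\dots$. Start with $A=Z_{ib}\cup Z'_{i,b-1}$, where $Z'_{i0}=\emptyset$. For every $D$ with $|D|\le2J$, estimate by sampling, to within $\lambda/4$, the probability that $D$ is not skew to $Y_b$ in $M_i/A$. If an estimate exceeds $3\lambda/4$, add that set $D$ to $A$ and repeat. Each addition increases $r_i(A)$, so there are at most $n$ of them. Let $Z'_{ib}$ be the final set $A$.

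Next, test (L4) on polynomially many samples of each pair in (P4), and return a violated pair if one is found. By Chernoff bounds, we may assume that all estimates are accurate, and that (P4) holds if no violation is found. Then (P3) holds too.

It remains to bound the cost. Adding $D$ increases $\Ex\,\nu_i(Y_b\mid A)$ by the expectation of $\sqcap(D,Y_b)$ in $M_i/A$, which is at least $\lambda/2$. On the other hand, $\nu_i(Y_b\mid Z'_{ib})$ is at most the sum, over the sets $I$ that make up $Y_b$, of the nullity of $I$ given $Z'_{ib}$ and the other such sets. Its expectation is therefore at most $4m\Phi_{ib}$. By \eqref{eq:Phi}, the number $n_{ib}$ of elements added at step $(i,b)$ satisfies
$$n_{ib}\le\frac{16Jm}{\lambda}\Phi_{ib}\le\epsilon_1\big(|Z'_{ib}|+5m\sigma\bar x(B_{\le b})\big),\qquad\text{where }\epsilon_1=\frac{16JmC}{\rho\Lambda}.$$
Since $\sum_{b'\ge b}\omega_{b'}\le2\omega_b$, inequality \eqref{eq:bands} gives
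$$c(Z')\le c(Z)+2\sum_{i,b}\omega_bn_{ib}\le c(Z)+2\epsilon_1\big(c(Z')+10mCW\Omega/\rho\big).$$
The claim follows when $\Lambda$ is large enough.
\end{proof}

We use the ellipsoid method in the following form \cite[Chapter 6]{GLS}. Suppose that an oracle answers each rational query point either by stopping or by returning a violated inequality of encoding length at most $\varphi$. Then, in time polynomial in $\varphi$ and the dimension, we can make the oracle stop or collect an infeasible system of returned inequalities.

\emph{Phases.} Fix $\bar x\in\bigcap_iP(M_i)$ with $w^\top\bar x\le\Omega$, and start with the empty reserve $Z$. A phase runs the ellipsoid method on the variables $(x,y)$. Its oracle checks (L1)--(L3) and $x\le\bar x$, and then calls Lemma \ref{lem:reserve}. A violated pair gives a violated inequality that is valid for (L4), and a reserve $Z'$ stops the run. There are three outcomes.

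\begin{enumerate}
\item A reserve with $\Psi(Z')-\Psi(Z)\le\rho^3k\Omega$ is found. We return $(\bar x,Z,x,y,Z')$.
\item A reserve with a larger increase is found. We replace $Z$ by $Z'$ and start a new phase.
\item The collected system is infeasible. Let $Q$ be the polyhedron defined by (L1)--(L3) and the inequalities obtained from (L4). Then $\bar x$ lies outside
$$Q^{\uparrow}=\{v\mid v\ge x\text{ for some }(x,y)\in Q\},$$
and linear programming gives an inequality that separates $\bar x$ from $Q^\uparrow$.
\end{enumerate}

Since $\Psi\le2Wk\Omega$, there are at most $H$ phases. By Lemma \ref{lem:reserve}, every reserve that occurs has cost at most $\rho^3\Omega$. Thus the first outcome gives a plan. In the third outcome, the facet complexity of $Q^\uparrow$ is bounded by a polynomial in the input size that does not depend on $\bar x$, and we choose the separating inequality within this bound.

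\emph{The outer search.} Run the ellipsoid method on $\bar x$. Its oracle separates over the matroid polytopes and $w^\top\bar x\le\Omega$, and then runs the phases. Report failure if the collected system becomes infeasible. If the guess is correct, then $x^*$ satisfies the initial constraints, and it lies in every $Q^\uparrow$ by Proposition \ref{prop:valid}. In this case the search must end with a plan. \qed

\section{Proofs for the rounding}
\label{sec:round}

\subsection{Proof of Theorem \ref{thm:mark}}
\label{sec:mark}

Consider one round and condition on the earlier rounds. The expected number of times that $f\in N(z)$ is marked by the slots with center $z$ is
\begin{equation}\label{eq:rate}
hR\mu_z\mu_f\theta_{zf}=h\max\Big\{R\theta_0\mu_z\mu_f,\ \frac{\tilde\mu_z\tilde\mu_f}{d_f^2}\Big\}.
\end{equation}
We call the first term of the maximum the \emph{floor}. Summed over all $f\in N(v)$ and all centers, it contributes at most $2hR\theta_0=h\delta/\tau$. Also, $\sum_{z:f\in N(z)}\tilde\mu_z=d_f$. Hence the expected number $\kappa_v$ of marks in $N(v)$ satisfies
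\begin{equation}\label{eq:kappa}
\kappa_v\le h\delta+h\sum_{f\in N(v)}\frac{\tilde\mu_f}{d_f}\le\frac{hd_v}{\delta}\le\frac{h(\bar a+1)}{\delta}\le\delta .
\end{equation}
Let $\kappa_{uv}$ be the expected number of slots of the round whose marks meet both $N(u)$ and $N(v)$.

\begin{lemma}\label{lem:quarter}
For every $v\in V$, we have $\sum_{u\in N(v)}\tilde\mu_u\kappa_{uv}\le hd_v(1/4+3\delta)$.
\end{lemma}

\begin{proof}
We divide the slots counted by $\kappa_{uv}$ into three cases.

\emph{Case 1. The center lies in $N(v)$.} These slots have $\sum_s\alpha_s\le hR2^{L+1}/(LJ_0)\le h\delta$.

\emph{Case 2. The center is not in $N(v)$, and some $f\in N(u)\cap N(v)$ is marked.} Let $c_f=\tilde\mu(N(f)\cap N(v))$. By \eqref{eq:rate}, the contribution to $\kappa_{uv}$ is at most
$$h\delta+h\sum_{f\in N(u)\cap N(v)}\frac{\tilde\mu_f(d_f-c_f)}{d_f^2}.$$
Multiplying the second term by $\tilde\mu_u$ and summing over $u\in N(v)$ gives
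$$h\sum_{f\in N(v)}\tilde\mu_f\frac{c_f(d_f-c_f)}{d_f^2}\le\frac{hd_v}{4}.$$

\emph{Case 3. There are marks in both $N(u)\setminus N(v)$ and $N(v)\setminus N(u)$.} For a center $z$ and a trajectory $I$, put $g_u=\rho\sum_{f\in I\cap N(u)}\theta_{zf}$. At scale $\ell$, this case has conditional probability at most $\min\{1,2^{-\ell}g_u\}\min\{1,2^{-\ell}g_v\}$. For every $g\ge0$, splitting the sum at $2^\ell=g$ shows that
$$\sum_\ell2^\ell\min\{1,2^{-\ell}g\}^2\le4g .$$
By the arithmetic-geometric mean inequality, (L2) and \eqref{eq:kappa}, the contribution is at most
$$\sum_z\frac{hR\mu_z}{LJ_0}\cdot2\,\Ex_{y_z}[g_u+g_v]=\frac2L(\kappa_u+\kappa_v)\le h\delta .$$

Adding the three cases proves the lemma.
\end{proof}

Use primes for values after the round. We have $\Ex a_v'\le a_v$. The slots of the round are independent, and each meets a given neighborhood with probability at most $\delta$. Therefore, also when $u=v$,
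$$\Ex[a_u'a_v']\le a_ua_v\exp\big(\kappa_{uv}/(1-\delta)^2\big)\le a_ua_v\big(1+(1+4\delta)\kappa_{uv}\big).$$
Lemma \ref{lem:quarter} now gives $\Ex[a_v'd_v']\le(1+\gamma h)a_vd_v$, where $\gamma=1/4+5\delta$. Hence, unconditionally, at the start of round $j$,
\begin{equation}\label{eq:second}
\Ex[a_vd_v]\le(1+\delta)\mathrm{e}^{\gamma hj}.
\end{equation}

We next show that the cap $\bar a$ loses little. Let $\phi(a)=a(1-\ln a/\ln\bar a)$, with $\phi(0)=0$. Capping does not decrease $\phi$, and $\ln(1/\xi_v)\le2\kappa_v$. Thus, given the earlier rounds,
$$\Ex\phi(a_v')\ge\xi_v\phi(a_v/\xi_v)\ge\phi(a_v)-\frac{2ha_vd_v}{\delta\ln\bar a}.$$
Since $a_v\in\{0\}\cup[1,\bar a]$, we have $a_v\ge\phi(a_v)$. By \eqref{eq:second} and the choice of $\bar a$, it follows that $\Ex a_v\ge1-\delta$ in every round.

By \eqref{eq:rate}, the expected number of times that $v$ is marked in round $j$ while $a_v>0$ is at least $h\mu_v\Ex[a_v/d_v]$. The Cauchy--Schwarz inequality gives $\Ex[a_v/d_v]\ge(\Ex a_v)^2/\Ex[a_vd_v]$. Summing over the rounds, the expected number of these marks is at least
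$$\mu_v\frac{(1-\delta)^2}{1+\delta}\cdot\frac{1-\mathrm{e}^{-\gamma\tau}}{\gamma}\ge\mu_v\frac{(1-\delta)^3}{(1+\delta)\gamma}.$$

Condition on one such mark. No earlier round has a mark in $N(v)$, because $a_v>0$. The other slots of the same round have one with probability at most $\delta$, by \eqref{eq:kappa}. Afterwards all multipliers in $N(v)$ vanish, so later marks there come only from the floor and have total expectation at most $\delta$. Hence the mark is clean with probability at least $1-2\delta$. At most one mark of $v$ is clean, and the theorem follows. \qed

\subsection{Proof of Theorem \ref{thm:veto}}
\label{sec:veto}

We need two lemmas. The first handles dependencies among many trajectories. It is an elementary instance of the principle that rare events with small influences have sharp thresholds (see \cite{KLLM}).

\begin{lemma}\label{lem:threshold}
Let $\beta(t)$ be the probability that $\Y^t$ has a given increasing property. Suppose that $\beta(4m)\le\lambda$, and that this bound still holds when any one set is added to $\Y^{4m}$. Then $\beta(2)\le(3\lambda+m^{-2})\beta(4m)$.
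\end{lemma}

\begin{proof}
By the mean value theorem, there is $t\in[2m,4m]$ with $t\beta'(t)\le2\beta(4m)$. Let $F_d$ be the Fourier weight at level $d$ of the indicator of the property under the law of $\Y^t$ (see \cite[Chapter 8]{OD}). Then $F_0=\beta(t)^2$ and $\sum_dF_d=\beta(t)$. Let $\iota_I\le\lambda$ be the probability that $I$ is pivotal. By Russo's formula,
$$F_1=\sum_It\pi_I(1-t\pi_I)\iota_I^2\le\lambda t\beta'(t).$$

Generate two copies of $\Y^t$ by using, for each $I$, a common draw with probability $2/t$ and independent draws otherwise. The sets included through a common draw have the law of $\Y^2$. If they have the property, then so do both copies. Hence
$$\beta(2)\le\sum_d(2/t)^dF_d\le\beta(t)^2+F_1+m^{-2}\beta(t),$$
which gives the claim.
\end{proof}

The second lemma handles two trajectories. For a loopless set $S$, let $\ex(S)$ be the number of its parallel classes minus its rank. Adding a non-loop never decreases $\ex$. It increases $\ex$ by one if the new element is spanned by $S$ but is parallel to no element of $S$.

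\begin{lemma}\label{lem:pair}
Let $I,I'$ be independent sets of size at most $J$, and let $S,S'$ be independently drawn $\rho$-samples of them. Then $\Ex\ex(S\cup S')\le\rho^3(2+\rho J)\sqcap(I,I')$.
\end{lemma}

\begin{proof}
Let $g=\sqcap(I,I')$. The quantity $\ex(S\cup S')$ is at most $\nu(S\setminus\cl(S')\mid S')$ plus the number of elements of $S\cap\cl(S')$ that are parallel to no element of $S'$.

At most $g$ elements of $I$ lie in $\cl(I')$, and each has a unique minimal spanning subset of $I'$. To be counted in the second term, such an element must be sampled together with this subset, which must have at least two elements. So the second term has expectation at most $\rho^3g$.

For the first term, let $g'=\nu(I\mid S')=\nu(S'\mid I)$. By \eqref{eq:basis}, $g'$ is at most a binomial variable with parameters $g$ and $\rho$. Thus $\Ex[g'^2]\le\rho g(1+\rho J)$.

Now fix $S'$. The set $I\setminus\cl(S')$ is loopless in $M/S'$, and it consists of a basis and a set $F$ of at most $g'$ further elements. The nullity of its sample is at most the number of sampled $f\in F$ that are spanned by the rest of the sample. For such an $f$, either another element of $F$ is sampled, or the whole fundamental circuit of $f$ is. Each $f$ therefore counts with probability at most $\rho^2g'$, and the first term has conditional expectation at most $\rho^2g'^2$.
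\end{proof}

Fix $i$ and $b$, and work in $M_i/Z'_{ib}$. Call two sets \emph{partners} if they are not skew. Let $I\subseteq B_b$ with $|I|\le J$. By (P3), a given partner $I'\subseteq B_{\le b}$ is the only partner of $I$ among the members of $\Y^{4m}$ in $B_{\le b}$ with probability at least $2m\pi_{I'}$. Consequently,
\begin{equation}\label{eq:partners}
\sum_{I'\subseteq B_{\le b}:\ \sqcap(I,I')>0}\pi_{I'}\le1
\qquad\text{and}\qquad
\sum_{I\subseteq B_b,\ I'\subseteq B_{\le b}}\pi_I\pi_{I'}\sqcap(I,I')\le\frac{\Phi_{ib}}{2m}.
\end{equation}
Moreover, \eqref{eq:bands}, \eqref{eq:Phi} and (P2) give
$$\Phi:=\sum_{i,b}\omega_b\Phi_{ib}=O(m\rho^{-2})\,\Omega/k .$$

Let $s$ be a slot in band $b$, and consider only the slots in bands up to $b$. Two distinct slots are partners if their trajectories are. We count the clean marks of $s$ that are vetoed by $i$, charge $\omega_b$ for each, and sum the expected charges over all $s$, $i$ and $b$. In the first three cases we bound the count by $J$.

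\emph{Case 1. The trajectory of $s$, or of a partner in band $b$, is dependent.} By \eqref{eq:load}, by (P4) with $X=\emptyset$, and by the first part of \eqref{eq:partners}, the total charge is at most $2J\sigma c(Z')=O(\rho)\,\Omega/k$.

\emph{Case 2. The slot $s$ has no partner, but $I_s$ is not skew to the union of the other trajectories.} Fix $I_s=I$. Consider the following increasing property of a family: the union of those members that lie in $B_{\le b}$ and are skew to $I$ is not skew to $I$. If $I'$ is skew to $I$ and $I\cup I'$ is skew to $Y_b$, then $I$ is skew to $Y_b\cup I'$. Hence (P3) gives the hypotheses of Lemma \ref{lem:threshold}. The other trajectories are dominated by $\Y^2$, and $\beta(4m)\le\Ex\,\nu_i(I\mid Z'_{ib}\cup Y_b)$. The total charge is at most
$$J(3\lambda+m^{-2})\Phi=(O(\rho)+o(1))\,\Omega/k .$$

\emph{Case 3. For some partner $s'$, the set $I_s\cup I_{s'}$ is not skew to the union of the remaining trajectories.} Given $I_s$ and $I_{s'}$, this has probability at most $\lambda$, by (P3). By \eqref{eq:partners}, the total charge is at most $J\lambda\Phi=o(1)\,\Omega/k$.

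Suppose that none of these cases occurs. If $s$ has no partner, then $i$ vetoes none of its marks. Otherwise let $s'$ be a partner. A mark of $s$ vetoed by $i$ is then spanned by the preceding marks of $s$ and $s'$ alone. Two cases remain.

\emph{Case 4. The partner lies in an earlier band.} The count is at most $\nu_i(S_s^+\mid Z'_{ib}\cup X_b)$. By \eqref{eq:basis}, its expectation given $I_s$ and $X_b$ is at most $\rho\,\nu_i(I_s\mid Z'_{ib}\cup X_b)$. The sets $I_s$ and $X_b$ are drawn independently, and $\Ex|X_b|\le\rho\sigma\bar x(B_{<b})$. By \eqref{eq:avg} and \eqref{eq:bands}, the total charge is at most
$$\frac Ck\Big(\rho^3+\frac{2C}{\Gamma}+\frac{2W}{k}\Big)\Omega=(\delta+O(\rho)+o(1))\,\Omega/k .$$

\emph{Case 5. The partner lies in band $b$.} Both trajectories are independent sets. At most $\ex(S_s^+\cup S_{s'}^+)$ vetoed marks of $s$ are parallel to no mark of $s'$. By Lemma \ref{lem:pair} and \eqref{eq:partners}, their total charge is at most
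$$\rho^3(2+\rho J)\frac{\Phi}{2m}=O(\rho)\,\Omega/k .$$

Now let $e$ be a clean mark that is parallel to a mark of $s'$. Since $e$ is clean, that mark lies in $[e]_i^{Z'}\setminus[e]_i^Z$. By \eqref{eq:load}, the expected number of such occurrences of $e$ is at most
$$\frac Ck\bar x_e\min\Big\{1,\ \frac Ck\,\bar x\big([e]_i^{Z'}\setminus[e]_i^Z\big)\Big\}.$$
Suppose that $g$ of the classes $[e]_i^{Z'}$ in band $b$ have $\bar x$-mass greater than $2$. Since $\bar x\in P(M_i)$, their total mass is at most $g+|Z'_{ib}|$, and hence at most $2|Z'_{ib}|$. For $e$ in any other class, $\bar x([e]_i^{Z'}\setminus[e]_i^Z)=\psi_i^{Z'}(e)-\psi_i^Z(e)$. By (P2), the total charge is at most
$$\frac Ck\Big(2c(Z')+\frac Ck\big(\Psi(Z')-\Psi(Z)\big)\Big)=O(\rho)\,\Omega/k .$$

The five cases add up to $(\delta+O(\rho)+o(1))\Omega/k$. This is at most $3\delta\Omega/k$ by the choice of $\rho$ and $k_0$. \qed

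\section{Proofs for the online implementation}
\label{sec:online}

For a slot $s$ and a period $t$, the \emph{$(s,t)$-context} of a configuration consists of the contents of all other slots and the part of the content of $s$ before period $t$. For $e\in E_t$, define the following functions of a configuration drawn from $\Pi$:
$$\eta_s(e)=\Pr[e\in I_s\mid I_s^{<t}],\qquad \hat\eta_s(e)=\Pr[e\in I_s\mid\text{the $(s,t)$-context}].$$
Constraint (L3) is preserved when $y_z$ is mixed with the empty set, so $\eta_s(e)\le pq_e$. Let $\Delta=\lfloor\sqrt k\rfloor$.

\subsection{The influence of one slot}

\begin{lemma}\label{lem:influence}
If $\Pr[e\in I_s]>0$, then $\Pr[\hat\eta_s(e)>\Delta\eta_s(e)\mid e\in I_s]=o(1)$.
\end{lemma}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $\delta$, $\rho$ and $\Lambda$ only. We write $\KL$ for relative entropy.

The marking processes of different bands are independent, so $\Pi$ can be generated in the order of the slots. Fix the contents of the slots before $s$, and the content of $s$ before period $t$. Given these data, $e\in I_s$ has probability $\eta_s(e)$. Let $P_0$ be the conditional law of the later slots, and let $P_1$ be their law when we also condition on $e\in I_s$. By Bayes' rule, $\hat\eta_s(e)/\eta_s(e)$ is the likelihood ratio $P_1/P_0$. Under $P_1$, the negative part of $\ln(P_1/P_0)$ has expectation at most $1$. Hence
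$$P_1[P_1/P_0>\Delta]\le\frac{\KL(P_1\|P_0)+1}{\ln\Delta}.$$
It suffices to show that $\KL(P_1\|P_0)$ has bounded expectation given $e\in I_s$.

The later slots depend on $s$ only through its marks. Let $Q_S$ be their law when $S_s=S$, and let $S'=S_s^{<t}$. Each element of $I_s$ is marked with probability at most $1/2$, so $P_0\ge2^{-J}Q_{S'}$. By convexity,
$$\KL(P_1\|P_0)\le J+\Ex\,\KL(Q_{S_s}\|Q_{S'}),$$
where the expectation is given the fixed data and $e\in I_s$. We apply the chain rule to $\KL(Q_S\|Q_{S'})$ for $S\supseteq S'$. The later trajectories have the same law on both sides. It remains to consider the marking and the keeping decisions.

\emph{Marking decisions.} Fix the marks of the later slots, and compare the multipliers $a$ and $a'$ that result from $S$ and $S'$. Let
$$\|a-a'\|=\sum_{v\in V}\mu_v|a_v-a_v'|,\qquad \Theta=\sum_z\sum_{f\in N(z)}\mu_z\mu_f|\theta_{zf}-\theta'_{zf}| .$$
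After the round of $s$, the multipliers differ only on $\bigcup_{f\in S}N(f)$. Thus $\|a-a'\|\le J\bar a$ at that point.

In a later round, $\theta_{zf}$ is a function of $(a_z,a_f,d_f)$ with a bounded Lipschitz constant. Since $\mu(N(v))\le1$ for all $v$, we have $\sum_f\mu_f|d_f-d_f'|\le\|a-a'\|$. Hence $\Theta$ is at most a bounded multiple of $\|a-a'\|$. Coupling the marks gives $\sum_v\mu_v|\xi_v-\xi_v'|\le hR\Theta$, and $\xi_v,\xi_v'\ge1/2$ by \eqref{eq:kappa}. So each round increases $\|a-a'\|$ by at most a bounded factor. As there are $\tau L$ rounds, $\Theta$ is bounded in all of them.

The relative entropy between Bernoulli variables with means $g$ and $g'\le1/2$ is at most $2(g-g')^2/g'$. Since $\theta'_{zf}\ge\theta_0$, each round contributes at most $2hR\Theta/\theta_0$. The total is bounded.

\emph{Keeping decisions.} A later mark that is vetoed under $S'$ is also vetoed under $S$. Each mark that is vetoed only under $S$ contributes $\ln(1/\delta)$, and the other marks contribute nothing.

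Suppose that a mark $f$ in band $b$ is vetoed by $i$ under $S$ but not under $S'$. Let $A$ consist of $Z'_{ib}$ and the marks that precede $f$ in slots other than $s$. Then $f\in\cl_i(A\cup S)\setminus\cl_i(A)$, and so
$$r_i(S\mid A\cup\{f\})=r_i(S\mid A)-1 .$$
The sets $A$ increase along the order of the marks, so this happens at most $J$ times for each $i$. It also implies the event $\mathcal E_{ib}$ that $I_s$ is not skew, in $M_i/Z'_{ib}$, to the union of the other trajectories in bands up to $b$.

Condition only on $I_s$. Group the bands by the value of $r_i(I_s\mid Z'_{ib})$. If this value is zero, then $\mathcal E_{ib}$ cannot occur. In each of the at most $J$ other groups, $\mathcal E_{ib}$ implies $\mathcal E_{ib'}$ for the last band $b'$ of the group. By (P3), $\Pr[\bigcup_b\mathcal E_{ib}\mid I_s]\le J\lambda$. Summing over the $k$ matroids, the expected contribution given $e\in I_s$ is at most $J^2\Lambda\ln(1/\delta)$, which is bounded.
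\end{proof}

\subsection{Proof of Theorem \ref{thm:online}}

\emph{The policy.} Before the first period, draw a configuration from $\Pi$. In period $t$, go through the slots in order, and resample the content of each slot $s$ from $\Pi$ conditioned on the $(s,t)$-context. This step preserves $\Pi$. It takes polynomial time, since a slot has at most $(3n+1)^J$ possible contents. We now couple these steps with the arrival in period $t$.

Call $e\in E_t$ \emph{overloaded} if $\Delta\sum_s\eta_s(e)>q_e$. This condition does not change during period $t$. When slot $s$ is about to be resampled, call $e$ \emph{testable} if it is not overloaded and $\hat\eta_s(e)\le\Delta\eta_s(e)$.

Partition $[0,1)$ into intervals $U_e$ of length $q_e$, for $e\in E_t$, and a remaining interval that represents no arrival. Draw $u$ uniformly from the interval of the actual outcome. Then $u$ is uniform on $[0,1)$ and independent of the current configuration. We maintain a set $A$, initially $[0,1)$, and write $|A|$ for its length.

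For slot $s$, choose for each testable $e$ an initial segment $A_e$ of $A\cap U_e$ of length $\hat\eta_s(e)|A|$. There is room for it, because the total length taken from $U_e$ in the period is at most $\Delta\sum_s\eta_s(e)\le q_e$. We distinguish two cases.
\begin{itemize}
\item If $u\in A_e$ for some $e$, resample $s$ conditioned also on $e\in I_s$, and call this occurrence of $e$ \emph{real}. Accept $e$ if it is a kept mark of $s$. Resample the remaining slots in this period with fresh randomness.
\item Otherwise, remove all the sets $A_e$ from $A$, and resample $s$ conditioned also on $I_s$ containing no testable element.
\end{itemize}
Until a real occurrence is found, $u$ is uniform on $A$ given all configurations produced so far. Each testable $e$ is therefore chosen with probability exactly $\hat\eta_s(e)$, and every step has the prescribed distribution. Thus the configuration always has law $\Pi$. All probabilities are rationals of polynomial length, and the bits of $u$ can be generated as needed.

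\emph{Feasibility.} A real element has actually arrived. After its step in period $t$, the part of a slot up to period $t$ never changes. So every accepted element is a kept mark of the final configuration, and the accepted set is independent in all $k$ matroids.

\emph{Value.} Condition on $e\in I_s$ in the final configuration, where $e\in E_t$. This occurrence is real unless one of the following holds.
\begin{enumerate}
\item Another trajectory meets $E_t$. The trajectories are drawn independently under $\Pi$, so by \eqref{eq:load} this has probability at most $\sigma x(E_t)\le\sigma$.
\item The element $e$ is overloaded. We have $\Delta\eta_s(e)\le\Delta pq_e\le q_e/2$. The sum $\Delta\sum_{s'\ne s}\eta_{s'}(e)$ is independent of $I_s$ and has expectation at most $\Delta\sigma q_e$. By Markov's inequality, the probability is at most $2\Delta\sigma$.
\item We had $\hat\eta_s(e)>\Delta\eta_s(e)$ when $s$ was resampled in period $t$. That step changes neither quantity, fixes whether $e\in I_s$, and produces a configuration with law $\Pi$. By Lemma \ref{lem:influence}, the probability is $o(1)$.
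\end{enumerate}
All three probabilities are $o(1)$. By \eqref{eq:load}, the expected value of the kept marks that are not accepted is at most $o(1)\,\sigma w^\top x=o(1)\,\Omega/k$. This is at most $\delta\Omega/k$ for $k\ge k_0$, which completes the proof. \qed

\end{document}
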